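\documentclass[10pt,conference]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}

\begin{document}

\title{Larger codes for three, four and five deletions\\ via consistent cutting of strings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A code corrects $t$ deletions if no two codewords of length $n$ share a subsequence of length $n-t$. Counting subsequences shows that the redundancy is at least about $t\log n$, while the best known codes, due to En Gad, have redundancy about $(2t-1)\log n$. We prove that redundancy $(2t-2+o(1))\log n$ suffices for $t=3,4,5$, over every fixed alphabet. This enlarges the best known codes by a factor of $n^{1-o(1)}$, and for three deletions it halves the gap to the lower bound. Our main tool holds for every $t$: a constant fraction of all strings can be cut into blocks of polylogarithmic length so that, simultaneously for all nearby pairs, each edit changes at most two consecutive blocks. This reduces the correction of $t$ deletions to a binary BCH code together with the detection of $t$ short bursts of substitutions.
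\end{abstract}

\section{Introduction}

Fix an alphabet $\Sigma$ of size $q\ge2$. For $X\in\Sigma^n$, let $D_t(X)$ be the set of subsequences of $X$ of length $n-t$. A code $C\subseteq\Sigma^n$ \emph{corrects $t$ deletions} if the sets $D_t(X)$, $X\in C$, are pairwise disjoint. Its \emph{redundancy} is $n\log q-\log|C|$, and we write $\rho_t(n)$ for the least redundancy of such a code. Logarithms are binary, $q$ and $t$ are fixed, and $n$ is large.

Determining $\rho_t(n)$ is a principal reason for studying the sets $D_t(X)$. Their sizes were bounded by Levenshtein \cite{Lev66}, Calabi and Hartnett \cite{Cal69}, and Hirschberg and Regnier \cite{HR}. Liron and Langberg \cite{LL} identified extremal strings with a given number of runs. Estimates of this kind lead to packing bounds on codes \cite{KK,CK}. Packing and a greedy choice of codewords give Levenshtein's bounds
$$
t\log n-O(1)\le\rho_t(n)\le 2t\log n+O(1).
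$$
The lower bound is tight for $t=1$. For binary codes and $t\ge2$, Alon et al.\ \cite{ABGHK} saved $\log\log n$ bits in the upper bound. Its leading coefficient was first lowered in 2026, when En Gad \cite{EG} proved that
$$
\rho_t(n)\le(2t-1)\log n+O(\log\log n).
$$
A parallel line of work on explicit codes \cite{BGZ,SB,GH,GSY} has recently reached the same coefficient \cite{Exp}.

\subsection{Our results and proof techniques}

\begin{theorem}[Main result]\label{t:main}
For every fixed alphabet and for $t\in\{3,4,5\}$,
$$
\rho_t(n)\le(2t-2)\log n+O\big((\log n)^{2/3}(\log\log n)^2\big).
$$
\end{theorem}

Table~\ref{tab} compares this with the earlier bounds. The theorem stops short of determining the leading coefficient of $\rho_t(n)$, and we obtain no new bound for $t\ge6$. Like the result of \cite{EG}, it is an existence statement.

\begin{table}[t]
\caption{The coefficient of $\log n$ in bounds on $\rho_t(n)$}\label{tab}
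\centering
\begin{tabular}{lccc}
 & $t=3$ & $t=4$ & $t=5$\\ \hline
Levenshtein \cite{Lev66} & 6 & 8 & 10\\
En Gad \cite{EG} & 5 & 7 & 9\\
Theorem~\ref{t:main} & \textbf{4} & \textbf{6} & \textbf{8}\\
Lower bound & 3 & 4 & 5
\end{tabular}
\end{table}

The proof has three steps, and the first two apply to every $t$.

We first cut strings into short blocks. Cutting at markers is a standard device \cite{BGZ,SB}, but an adversary can destroy a marker and thereby renumber all later blocks. Randomized decompositions such as that of Bhattacharya and Kouck\'y \cite{BK} succeed for a given pair of strings with good probability, whereas a code must handle all pairs at once. We define each cut by a weak vote of many substrings, so that a few edits can move a cut slightly but cannot create or destroy one. The voting rule has to be tailored to the string. We show that a constant fraction of all strings can choose their rules so that \emph{any} two nearby strings choose the same rule.

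Next we consider the parities of the block lengths. An insertion or deletion changes at most two blocks and changes the total length by one, so it flips exactly one parity. A binary BCH code, costing $t\log n$ bits, therefore forces the $2t$ edits between two confusable strings to occur in $t$ nearby pairs. The two sequences of blocks then differ in only $t$ short bursts.

Finally, for $t=3,4,5$ we detect $t$ bursts with about $(t-2)\log n$ bits. The closest earlier result is due to Yekhanin \cite{Yek}, who obtains the redundancy coefficient $d-3$ for Hamming distance $d$ by lifting moment equations to the reals. Combining algebraic checks with Behrend's spheres \cite{Beh} goes back to Ruzsa \cite{Ruz}. Our last step is in the same spirit. It needs a separate argument because a burst changes several symbols, yet has to be paid for as a single error.

\subsection{Structure}
Section~\ref{sec:tools} collects four elementary tools. Section~\ref{sec:cut} proves the cutting theorem, and Section~\ref{sec:red} reduces deletions to bursts. In Section~\ref{sec:upper} we construct the checks for bursts and prove Theorem~\ref{t:main}.

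\section{Tools for separating strings}\label{sec:tools}

An \emph{edit} is an insertion, deletion or substitution of one letter, and $d(X,Y)$ is the least number of edits that transform $X$ into $Y$. We write $[N]=\{1,\dots,N\}$.

\subsection{Algebraic checks and spheres}

\begin{lemma}[BCH codes, see \cite{MS}]\label{l:bch}
There is a linear map from $\F_2^N$ to $\F_2^{t\lceil\log(N+1)\rceil}$ that is nonzero on every vector of weight between $1$ and $2t$.
\end{lemma}

\begin{lemma}[Checking a multiset]\label{l:multi}
Fix $m$, and let $E$ be a finite set with $|E|\ge2$. There is a function of finite multisets over $E$, with values of $O(\log|E|)$ bits, that distinguishes any two distinct multisets obtained from each other by replacing at most $m$ elements.
\end{lemma}
\begin{IEEEproof}
Embed $E$ in a prime field of size $O(|E|)$ and characteristic larger than $m$, and record the first $m$ power sums. If these agree, then Newton's identities show that the removed elements and the added elements are the roots of the same polynomial.
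\end{IEEEproof}

Call a real vector \emph{one-sided} if its entries sum to zero and it has exactly one positive entry or exactly one negative entry. A nonzero vector with sum zero and at most three nonzero entries is always one-sided.

\begin{lemma}[Behrend's observation \cite{Beh}]\label{l:sphere}
If $y_1,\dots,y_r$ are distinct points of a Euclidean sphere and $(c_1,\dots,c_r)$ is one-sided, then $\sum_i c_iy_i\ne0$.
\end{lemma}
\begin{IEEEproof}
Otherwise one of the points is a convex combination of the others. But every point of the sphere is an extreme point of the ball.
\end{IEEEproof}

\subsection{Making a common choice}

The next lemma lets many vertices of a graph make choices on which all neighbors agree. Its proof is a form of padded decomposition \cite{CKR}, carried out with Poisson sampling as in \cite{LE}. The bound does not depend on the degrees of the graph.

\begin{lemma}[Common choice]\label{l:choice}
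Let $\cX$ be the vertex set of a finite graph and let $Z$ be a finite set. For each $X\in\cX$ let $\mu_X,\nu_X:Z\to[0,\infty)$ satisfy $\sum_z\mu_X(z)\ge1/2$ and $\sum_z\nu_X(z)\le1$. Suppose that $\mu_Y\le K\nu_X$ pointwise whenever $Y$ equals $X$ or is adjacent to it.

Then there are a set $\cF\subseteq\cX$ with $|\cF|\ge|\cX|/(2eK)$ and a map $z:\cF\to Z$ such that $\mu_X(z(X))>0$ for all $X\in\cF$, and $z(X)=z(Y)$ for all adjacent $X,Y\in\cF$.
\end{lemma}
\begin{IEEEproof}
Place an independent Poisson process of rate $1/K$ on each ray $\{z\}\times(0,\infty)$. Let
\begin{align*}
A_X&=\{(z,h):h\le\mu_X(z)\},\\
B_X&=\{(z,h):h\le K\nu_X(z)\}.
\end{align*}
Put $X$ in $\cF$ if $B_X$ contains exactly one point and that point lies in $A_X$. In that case let $z(X)$ be its first coordinate.

The expected number of points is at least $1/(2K)$ in $A_X$ and at most $1$ in $B_X\supseteq A_X$. Hence $\Pr[X\in\cF]\ge1/(2eK)$, and some outcome gives a set $\cF$ of the stated size. If $X,Y\in\cF$ are adjacent, then the point of $Y$ lies in $A_Y\subseteq B_X$, so it is also the point of $X$.
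\end{IEEEproof}

\section{Consistent cutting}\label{sec:cut}

\begin{theorem}[Cutting theorem]\label{t:cut}
Fix $q$ and $D$. For all large $n$ there are an integer $N=O(n/\log^4n)$ and a set $\cF\subseteq\Sigma^n$ of size $\Omega(q^n)$ with the following property. Each $X\in\cF$ has a rule that writes every string $U$ with $d(X,U)\le D$ as a concatenation $U=U_1\cdots U_N$ of possibly empty blocks of length $O(\log^4n)$, and:
\begin{itemize}
\item[(i)] If $X,Y\in\cF$ and $d(X,Y)\le D$, then $X$ and $Y$ have the same rule.
\item[(ii)] If $U$ and $V$ are within distance $D$ of $X$ and $d(U,V)=1$, then $U_j=V_j$ for all $j$ outside some pair of consecutive indices.
\end{itemize}
\end{theorem}

The rest of this section proves the theorem. Set
$$
k=\lceil3\log n\rceil,\qquad R=k^4,\qquad N=\lceil n/(5R)\rceil .
$$

\subsection{Windows and the effect of an edit}

Extend every string $U$ to the right by a fixed sequence $\#_1,\#_2,\dots$ of distinct new symbols. The \emph{window} $w_i(U)$ is the substring of length $k$ that starts at position $i\ge1$. The \emph{stretch} at $i$ is the multiset $\{w_i(U),\dots,w_{i+R-1}(U)\}$.

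Let $\cX$ consist of the strings in $\Sigma^n$ whose windows are pairwise distinct. In a uniformly random string, two given windows without new symbols agree with probability $q^{-k}$, even if they overlap. A window containing a new symbol occurs only once. Hence $|\cX|\ge(1-1/n)q^n$.

Say that an edit from $U$ to $V$ is \emph{at $a$} if it deletes or substitutes the $a$th letter, or inserts a letter directly after the first $a$ letters. Put $\epsilon=|V|-|U|$, and define
$$
\pi(i)=\begin{cases}i&\text{if } i\le a,\\ i+\epsilon&\text{if } i>a.\end{cases}
$$

\begin{lemma}\label{l:edit}
The stretch of $V$ at $\pi(i)$ is obtained from the stretch of $U$ at $i$ by replacing at most $k+1$ windows. The two stretches are equal unless $i\le a<i+R+k$.
\end{lemma}
\begin{IEEEproof}
We have $w_h(U)=w_{\pi(h)}(V)$ unless $a-k<h\le a$. This gives the second claim. In the remaining case these $k$ windows may be lost, and at most one more is pushed out of the right end of the stretch.
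\end{IEEEproof}

\subsection{Keys and placements}

Let $\mathcal W$ be the finite set of windows that occur at positions at most $4n$ in strings of length between $n-D$ and $n+D$.

\begin{definition}
A \emph{key} $z$ consists of $N$ functions $z_j:\mathcal W\to\{-1,1\}$. The \emph{score} $S_j(U,i)$ is the sum of $z_j$ over the stretch of $U$ at $i$. The \emph{$j$th cut} $c_j(U)$ is the least $i\le3n$ with $S_j(U,i)\ge k^3/2$, if there is one. We put $c_0(U)=1$. The block $U_j$ consists of the letters of $U$ at the positions $i$ with $c_{j-1}(U)\le i<c_j(U)$ and $i\le|U|$.
\end{definition}

A key is thus a rule for cutting. To produce keys that work well near a string $X$, we bias their values along $N$ stretches of $X$.

A \emph{placement} is a sequence of integers $p=(p_1,\dots,p_N)$. Write $p_0=0$ and $p_j-p_{j-1}=10R+g_j$. The placement is \emph{narrow} if all $|g_j|\le k$, and \emph{wide} if all $|g_j|\le k+D$. Its weight is
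$$
\omega(p)=\prod_{j=1}^N\frac{2^{-|g_j|}}3 .
$$
The weights form a probability distribution, and narrow placements have total weight at least $1-N2^{-k}=1-o(1)$. Every wide placement has $1.9n\le p_N\le2.1n$.

For $X\in\cX$ and a wide placement $p$, let $P_{X,p}$ be the distribution on keys in which all values $z_j(w)$ are independent, with mean $1/k$ if $w$ belongs to the stretch of $X$ at $p_j$, and mean $0$ otherwise. A key \emph{fits} $(X,p)$ if, for every $j$,
\begin{equation}\label{e:fit}
\begin{aligned}
S_j(X,p_j)&\ge3k^3/4,\\
S_j(X,i)&\le k^3/4\quad\text{for all }i\le p_j-R.
\end{aligned}
\end{equation}
Since the windows of $X$ are distinct, each of these scores is a sum of $R=k^4$ independent signs. Its mean is $k^3$ in the first line and $0$ in the second. By Hoeffding's inequality, each of the $O(n^2)$ conditions fails with probability at most $e^{-k^2/32}$. A key drawn from $P_{X,p}$ therefore fits $(X,p)$ with probability $1-o(1)$. Define
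\begin{align*}
\mu_X(z)&=\sum_{p\text{ narrow}}\omega(p)P_{X,p}(z)\,\mathbf 1[z\text{ fits }(X,p)],\\
\nu_X(z)&=\sum_{p\text{ wide}}\omega(p)P_{X,p}(z).
\end{align*}
The total mass of $\mu_X$ is at least $1/2$, and that of $\nu_X$ is at most $1$.

\begin{lemma}[Nearby strings favor the same keys]\label{l:dom}
If $X,Y\in\cX$ and $d(X,Y)\le D$, then $\mu_Y\le4^De^{3D}\nu_X$.
\end{lemma}
\begin{IEEEproof}
Fix a sequence of at most $D$ edits from $Y$ to $X$. Given a narrow placement $p$, apply the maps $\pi$ of these edits to its entries, and call the result $p'$.

Each map changes at most one of the $g_j$, and changes it by one. Each map is also at most two-to-one on the placements in question: the only positions it can merge are $a$ and $a+1$, and at most one entry occupies them. Thus $p'$ is wide, $\omega(p)\le2^D\omega(p')$, and $p\mapsto p'$ is at most $2^D$-to-one.

Consecutive entries are more than $R+k$ apart throughout. By Lemma~\ref{l:edit}, each edit therefore alters at most one of the $N$ chosen stretches, in at most $k+1$ windows. So at most $D(k+1)$ values are biased under $P_{Y,p}$ but not under $P_{X,p'}$, and vice versa. For every key $z$ and large $n$,
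$$
\frac{P_{Y,p}(z)}{P_{X,p'}(z)}\le\left(\frac{1+1/k}{1-1/k}\right)^{D(k+1)}\le e^{3D}.
$$
Summing over $p$ proves the lemma.
\end{IEEEproof}

\subsection{Proof of the cutting theorem}

Join two strings of $\cX$ when their distance is at most $D$. Lemmas~\ref{l:choice} and~\ref{l:dom} give a set $\cF$ of size $\Omega(q^n)$ and keys $z(X)$ that satisfy (i). Fix $X\in\cF$. Since $\mu_X(z(X))>0$, its key fits $(X,p)$ for some narrow placement $p$.

Let $d(X,U)\le D$. Along a shortest sequence of edits between $X$ and $U$, in either direction, the maps $\pi$ move a position by at most $D$. By Lemma~\ref{l:edit} they change its score by at most $2D(k+1)<k^3/4$. Together with \eqref{e:fit}, this shows that every cut of $U$ exists and that
\begin{equation}\label{e:cut}
p_j-R-D<c_j(U)\le p_j+D .
\end{equation}
Hence the cuts increase with $j$, the last one exceeds $|U|$, and each block has length at most $12R$.

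For (ii), let the edit from $U$ to $V$ be at $a$. Call the index $j$ \emph{left} if $j=0$ or $p_j<a-3R$, and \emph{right} if $p_j>a+3R$. At most one index is neither, and $N$ is right.

If $j\ge1$ is left, then $S_j(U,i)=S_j(V,i)$ for all $i\le p_j+D$. By \eqref{e:cut}, $c_j(V)=c_j(U)<a$. If $j$ is right, then both cuts exceed $a+1$ by \eqref{e:cut}, and $S_j(U,i)=S_j(V,i+\epsilon)$ for $i>a$. Hence $c_j(V)=c_j(U)+\epsilon$.

It follows that $U_j=V_j$ whenever $j-1$ and $j$ are both left or both right. This leaves one block or two consecutive blocks, and Theorem~\ref{t:cut} is proved.

\section{From deletions to bursts}\label{sec:red}

\begin{definition}
A function $H$ on $[Q]^N$ \emph{detects $m$ bursts} if $H(s)\ne H(s')$ whenever $s\ne s'$ and the positions at which they differ can be covered by $m$ intervals of length three. Its \emph{cost} is the logarithm of the size of its range.
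\end{definition}

\begin{theorem}[Reduction]\label{t:red}
For every fixed $q$ and $t$ there are $Q=(\log n)^{O(1)}$ and $N=O(n/\log^4n)$ with the following property. If a function of cost $h$ on $[Q]^N$ detects $t$ bursts, then
$$
\rho_t(n)\le t\log n+h+O(1).
$$
\end{theorem}
\begin{IEEEproof}
Apply Theorem~\ref{t:cut} with $D=2t$. Greedily color the strings of length at most $12R$ so that distinct strings at distance at most $2D$ receive different colors. This uses $(\log n)^{O(1)}$ colors. The \emph{symbol} of a block is the pair formed by its length and its color. Let $s(X)\in[Q]^N$ list the symbols of the blocks of $X\in\cF$.

We first check that distinct $X,Y\in\cF$ with $d(X,Y)\le D$ have $s(X)\ne s(Y)$. Suppose not. Then corresponding blocks have equal lengths, so they occupy the same positions. One edit changes the substring at a fixed interval of positions of the extended string by at most two edits. Hence $d(X_j,Y_j)\le2D$ for all $j$; new symbols in the intermediate substrings can be replaced by a fixed letter of $\Sigma$. The colors agree, so $X_j=Y_j$ for all $j$, a contradiction.

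Classify the strings $X\in\cF$ by $H(s(X))$, where $H$ is the given function, and by the image under Lemma~\ref{l:bch} of the parity vector $(|X_j|\bmod2)_{j\in[N]}$. The largest class $C$ has redundancy at most $t\log n+h+O(1)$.

Suppose that distinct $X,Y\in C$ share a subsequence of length $n-t$. Pass from $X$ to $Y$ by $t$ deletions and $t$ insertions, and cut every string on the way by the common rule of $X$ and $Y$. Each step changes the total length by one and changes at most two consecutive blocks. It therefore flips the parity of exactly one block. If that block has index $j$, then the step changes no block outside $\{j-1,j,j+1\}$.

The parity vectors of $X$ and $Y$ thus differ in at most $2t$ places, and by Lemma~\ref{l:bch} they are equal. So every index is flipped an even number of times, and at most $t$ distinct indices are flipped at all. Consequently $s(X)$ and $s(Y)$ differ only within $t$ intervals of length three. As they are distinct, $H(s(X))\ne H(s(Y))$, a contradiction.
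\end{IEEEproof}

\section{Our upper bound}\label{sec:upper}

Theorem~\ref{t:main} follows from Theorem~\ref{t:red} and the next theorem with $m=t$.

\begin{theorem}[Detecting bursts]\label{t:burst}
Let $m\in\{3,4,5\}$, $Q=(\log n)^{O(1)}$ and $N\le n-22$. Some function on $[Q]^N$ detects $m$ bursts at cost at most
$$
(m-2)\log n+O\big((\log n)^{2/3}(\log\log n)^2\big).
$$
\end{theorem}

\subsection{Frames, types and labels}

Pad each word with a fixed symbol, at least $11$ times on each side, so that its positions are $0,\dots,n-1$. The \emph{frame} at $p$ is the interval $\{p,\dots,p+10\}$.

Let $s\ne s'$ differ only within $m\le5$ intervals of length three. Each interval is split by the frames at $p\equiv\alpha\pmod{11}$ for only two residues $\alpha$. We can therefore fix an $\alpha$ for which no interval is split. Then $s$ and $s'$ differ in exactly $r$ of these frames, where $1\le r\le m$. Let the frames be at $p_1,\dots,p_r$.

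Put $A=\Z_{11}\times[Q]$, and let $\mathbf e_{j,v}\in\mathbb R^A$ be the unit vector indexed by $(j\bmod11,v)$. The \emph{type} of the $i$th changed frame is
$$
\tau_i=\sum_{j=p_i}^{p_i+10}\big(\mathbf e_{j,s_j}-\mathbf e_{j,s'_j}\big).
$$
It belongs to the set $\cT$ of nonzero vectors in $\{0,\pm1\}^A$ with at most $22$ nonzero entries, and $|\cT|=(\log n)^{O(1)}$. Two proportional types are equal up to sign, both over the reals and modulo an odd prime. For $0\le u\le10$, let $\tau^{(u)}$ be the part of $\tau$ on the coordinates with residue $\alpha+u$. We extend functions on $A$ linearly to vectors.

Let $\ell=\lceil(\log n)^{1/3}\rceil$ and $M=\lceil n^{1/\ell^2}\rceil$, so that $\log M=\Theta(\ell)$. Split the $\ell^2$ base-$M$ digits of a position $j$ into $\ell$ groups, and read each group as a polynomial. This gives a \emph{label} $x(j)=(x_0,\dots,x_{\ell-1})\in\Z[\theta]^\ell$, whose entries have degree less than $\ell$ and coefficients in $[0,M)$, such that
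\begin{equation}\label{e:digits}
j=\sum_{a=0}^{\ell-1}x_a(M)\,M^{\ell a}.
\end{equation}

The \emph{class} of the frame at $p$ consists of the sum of the squares of the entries of $x(p)$, together with the differences $x(p+u)-x(p)$ for $1\le u\le10$. The sum of squares is a polynomial with at most $(\ell M)^{4\ell}$ possible values. The difference $x(j+1)-x(j)$ is determined by the number of carries, so it has at most $\ell^2$ values. Hence there are $2^{O(\ell^2)}$ classes.

\subsection{Choosing the coefficients}

Given vectors $\tau_1,\dots,\tau_r$ with sum zero, we call a real linear functional $\psi$ \emph{one-sided} if the vector $(\psi(\tau_1),\dots,\psi(\tau_r))$ is one-sided.

\begin{lemma}[Sign patterns]\label{l:sign}
Let $\tau_1,\dots,\tau_r\in\cT$ have sum zero.
\begin{itemize}
\item[(i)] Suppose that $r\in\{2,3\}$, or that $r=4$ and no two of the types sum to zero. Then there is a nonempty open set of one-sided functionals.
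\item[(ii)] If $r=5$, there is a nonempty open set of pairs $(\varphi,\varphi')$ of functionals whose span contains a one-sided $\psi$. If $\tau_4=-\tau_5$, we may also require that $\psi(\tau_4)=0$.
\end{itemize}
\end{lemma}
\begin{IEEEproof}
Consider first any two, three or four nonzero real vectors with sum zero. Call a functional \emph{generic} if it vanishes on none of them. For two or three vectors, every generic functional is one-sided. For four vectors, we claim that either some generic functional is one-sided, or the vectors split into two oppositely directed pairs.

Indeed, suppose that every generic functional is positive on exactly two of them. Let $\Lambda$ be a line spanned by one of the vectors. Take a functional that vanishes on $\Lambda$ and on none of the vectors outside $\Lambda$, and perturb it in two opposite directions. The number of positive values is two for both perturbations, so $\Lambda$ contains equally many of the vectors in each direction. This proves the claim. Part (i) follows, since oppositely directed types sum to zero.

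For (ii), fix $i$ and reduce the other four types modulo the line through $\tau_i$. The images have sum zero. They are not all zero, because five vectors $\pm\tau_i$ cannot sum to zero. Suppose that the nonzero images admit a generic one-sided functional $\psi_0$, which we view as a functional vanishing on $\tau_i$. Choose $\psi_1$ with $\psi_1(\tau_i)=1$. For all $(\varphi,\varphi')$ near $(\psi_0,\psi_1)$, the functional
$$
\psi=\varphi'(\tau_i)\,\varphi-\varphi(\tau_i)\,\varphi'
$$
vanishes on $\tau_i$ and has the same signs as $\psi_0$ on all five types, as required. This applies whenever $\tau_i$ is proportional to another type, since then at most three images are nonzero. In particular it covers the case $\tau_4=-\tau_5$.

We may now assume that no two types are proportional, and that for every $i$ the other four split into two proportional pairs modulo $\tau_i$. After renumbering, $\tau_1,\tau_2,\tau_5$ span a plane $\Pi$ and $\tau_3,\tau_4,\tau_5$ span a plane $\Pi'$. If $\Pi\ne\Pi'$, the planes meet only in the line through $\tau_5$, so $\tau_3\notin\Pi$. Modulo $\tau_1$, the partner of $\tau_3$ must then be $\tau_4$. This puts $\tau_1$ in $\Pi\cap\Pi'$, a contradiction.

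Hence all five types lie in $\Pi$. The pairs $(\varphi,\varphi')$ that restrict to a basis of the dual of $\Pi$ form a nonempty open set, so it suffices to find a single one-sided functional. Take two coordinate functionals that are independent on $\Pi$, and let $v,v'\in\{0,\pm1\}^5$ be their values on the types. Each of these vectors has sum zero, and so has two or four nonzero entries. If one of them has two, it is one-sided. Otherwise their supports share at least three indices, and one of $v+v'$ and $v-v'$ vanishes at two of those indices. That vector is nonzero, has sum zero and has at most three nonzero entries, so it is one-sided.
\end{IEEEproof}

Different tuples of types need different functionals. We accommodate all of them at once by using polynomial coefficients. For $f:A\to\Z[\theta]$, let $f_\xi$ be the real functional obtained by setting $\theta=\xi$.

\begin{lemma}[Universal coefficients]\label{l:univ}
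There are $\delta=O(\log\log n)$, $\Gamma=2^{O(\delta\log\delta)}$ and functions $f,f':A\to\Z[\theta]$, whose values have degree less than $\delta$ and coefficients of absolute value at most $\Gamma$, with the following property. For every tuple covered by Lemma~\ref{l:sign} there is a transcendental real $\xi$ such that $f_\xi$ is one-sided in case (i), and the span of $f_\xi,f'_\xi$ contains a functional $\psi$ as specified in case (ii).
\end{lemma}
\begin{IEEEproof}
For each tuple, Lemma~\ref{l:sign} gives a nonempty open set of suitable pairs of functionals; in case (i) the second functional is arbitrary. We may take this set to be invariant under multiplication by nonzero scalars, and to depend only on the at most $110$ coordinates that the tuple uses. Up to renaming coordinates, the number of tuples is bounded by an absolute constant. So there is an absolute constant $C_0$ such that each of these open sets contains a pair of functions from $A$ to $\{-C_0,\dots,C_0\}$.

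A uniformly random such pair lies in a given open set with probability at least $(2C_0+1)^{-220}$, and there are $(\log n)^{O(1)}$ tuples. Hence some list of $\delta=O(\log\log n)$ pairs $(\varphi_a,\varphi'_a)$ meets all the open sets. Put
$$
(f,f')=\sum_{a=1}^{\delta}(\varphi_a,\varphi'_a)\prod_{b\in[\delta]\setminus\{a\}}(\theta-b).
$$
At $\theta=a$ this is a nonzero multiple of $(\varphi_a,\varphi'_a)$. By openness, any transcendental $\xi$ close enough to the appropriate $a$ will do.
\end{IEEEproof}

Applying the lemma to $(\tau,-\tau)$ shows that $f(\tau)$ is a nonzero polynomial for every $\tau\in\cT$. Let $c=f_M$. The coefficients of $f(\tau)$ have absolute value at most $22\Gamma<M-1$, so
\begin{equation}\label{e:c}
0<|c(\tau)|<M^\delta<n\qquad(\tau\in\cT).
\end{equation}
Fix a prime $P$ between $55n|\cT|^2$ and twice that number. For $g:A\to\F_P$ and a residue $\alpha$, define in $\F_P$
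$$
b_\alpha(\tau)=g(\tau)+2\sum_{u=0}^{10}u\,c(\tau^{(u)}),\qquad
\beta_\alpha(\tau)=\frac{b_\alpha(\tau)}{c(\tau)} .
$$

\begin{lemma}[Separated offsets]\label{l:offset}
There is a $g$ such that, for every $\alpha$ and all types $\tau\ne\pm\sigma$, the difference $\beta_\alpha(\tau)-\beta_\alpha(\sigma)$ is not congruent modulo $P$ to any integer in $[-2n,2n]$.
\end{lemma}
\begin{IEEEproof}
The vector $\tau/c(\tau)-\sigma/c(\sigma)$ is nonzero over $\F_P$. For a uniformly random $g$, the difference is therefore uniform in $\F_P$. The total probability of failure is at most $11|\cT|^2(4n+1)/P<1$.
\end{IEEEproof}

\subsection{The checks}

We use four checks on a word $s$. In each formula, the first argument of $f$, $c$ or $g$ is read modulo $11$.

\begin{itemize}
\item For each residue $\alpha$, form the multiset of pairs (class, content) of the frames at $p\equiv\alpha\pmod{11}$. The check $H_0(s)$ applies Lemma~\ref{l:multi} to each of these $11$ multisets.
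\item $H_1(s)=\sum_j f(j,s_j)\,x(j)$, with all coefficients reduced modulo $T=111\,\delta\Gamma M$.
\item $H_2(s)=\sum_j\big(c(j,s_j)\,j^2+g(j,s_j)\,j\big)\bmod P$.
\item $H_3(s)$ is defined like $H_1(s)$, with $f'$ in place of $f$.
\end{itemize}

The cost of $H_0$ is $O(\ell^2)$, and that of $H_2$ is at most $\log n+O(\log\log n)$. Each of $H_1$ and $H_3$ costs at most
$$
\ell(\ell+\delta)\log T=\log n+O(\ell^2\delta\log\delta).
$$
Thus $H=(H_0,\dots,H_{m-2})$ has the cost stated in Theorem~\ref{t:burst}.

\begin{IEEEproof}[Proof of Theorem~\ref{t:burst}]
Suppose that $H(s)=H(s')$, where $s$, $s'$, $\alpha$, $p_i$ and $\tau_i$ are as above. By $H_0$, the changed frames of each class carry the same multiset of contents in $s$ as in $s'$. Therefore
\begin{equation}\label{e:class}
\text{the types in each class sum to zero.}
\end{equation}
In particular, every class that occurs contains at least two changed frames.

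Before reduction modulo $T$, the difference of the sums that define $H_1$ is
\begin{multline*}
\sum_i f(\tau_i)\,x(p_i)\\
+\sum_{u}\sum_i f(\tau_i^{(u)})\big(x(p_i+u)-x(p_i)\big).
\end{multline*}
The second term vanishes by \eqref{e:class}, because $x(p+u)-x(p)$ is constant on each class. The coefficients of the first term have absolute value at most $110\,\delta\Gamma M<T$. Hence
\begin{equation}\label{e:lin}
\sum_{i=1}^r f(\tau_i)\,x(p_i)=0\quad\text{in }\Z[\theta]^\ell .
\end{equation}
When $m=5$, the same equation holds for $f'$.

If we substitute a transcendental real number for $\theta$, the labels $x(p_i)$ become distinct points of $\mathbb R^\ell$, and the labels of any one class lie on a common sphere. We distinguish three cases.

\emph{Case 1: $r\le3$, or $r=4$ and no two types sum to zero.} By \eqref{e:class}, all the changed frames have the same class. Evaluate \eqref{e:lin} at the number $\xi$ given by Lemma~\ref{l:univ}. The result contradicts Lemma~\ref{l:sphere}.

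\emph{Case 2: $r=5$.} Here $m=5$. Either all five frames have the same class, or there are two classes, of sizes three and two. In the latter situation number the frames so that the smaller class is $\{4,5\}$; then $\tau_4=-\tau_5$. Evaluate \eqref{e:lin} and its counterpart for $f'$ at the number $\xi$ given by Lemma~\ref{l:univ}. A real combination of the two equations has the one-sided coefficients $\psi(\tau_i)$, and these are supported on a single class. This again contradicts Lemma~\ref{l:sphere}.

\emph{Case 3: $r=4$ and two types sum to zero.} Here $m\ge4$, and we may write $(\tau_1,\dots,\tau_4)=(\tau,-\tau,\sigma,-\sigma)$. Setting $\theta=M$ in \eqref{e:lin} and using \eqref{e:digits} gives the integer equation
\begin{equation}\label{e:pair}
c(\tau)(p_1-p_2)=c(\sigma)(p_4-p_3).
\end{equation}
By \eqref{e:c}, both sides are nonzero modulo $P$.

Now write $j=p_i+u$ in the difference of the values of $H_2$. The terms without a factor $p_i$ are a fixed linear function of $\tau_i$, so they cancel in the sum over $i$. What remains is $\sum_i\big(c(\tau_i)p_i^2+b_\alpha(\tau_i)p_i\big)\equiv0$, that is,
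\begin{multline*}
c(\tau)(p_1-p_2)\big(p_1+p_2+\beta_\alpha(\tau)\big)\\
\equiv c(\sigma)(p_4-p_3)\big(p_3+p_4+\beta_\alpha(\sigma)\big)\pmod P .
\end{multline*}
Dividing by \eqref{e:pair}, we obtain
$$
\beta_\alpha(\tau)-\beta_\alpha(\sigma)\equiv p_3+p_4-p_1-p_2\pmod P .
$$
Lemma~\ref{l:offset} forces $\sigma=\pm\tau$. Exchanging the last two frames if necessary, we may assume that $\sigma=\tau$. The last congruence then gives $p_1+p_2=p_3+p_4$, and \eqref{e:pair} gives $p_1-p_2=p_4-p_3$. Hence $p_1=p_4$, a contradiction.
\end{IEEEproof}

\section{Concluding remarks}

We have shown that, at a constant cost in redundancy, strings can be cut so that an edit acts as a short burst of substitutions. For every fixed $t$, correcting $t$ deletions then costs at most $t\log n+O(1)$ bits more than detecting $t$ bursts. Our checks for three, four and five bursts give the coefficients $4$, $6$ and $8$. If the parity step is omitted, the same proof turns a function that detects $2t$ bursts into a code for $t$ arbitrary edits. The case $m=4$ of Theorem~\ref{t:burst} thus extends the bound of Theorem~\ref{t:main} to $t=2$, where it meets the lower bound to first order.

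Three questions remain open. The first is whether $m\ge6$ bursts can be detected at cost $(m-2+o(1))\log n$; by Theorem~\ref{t:red}, this would give the coefficient $2t-2$ for every $t\ge2$. The second is whether the keys of Section~\ref{sec:cut} can be chosen in polynomial time. The third is the true coefficient for three deletions, which now lies between $3$ and $4$.

\end{document}
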